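# Complex structures on Iwasawa manifolds: the homotopy type in every dimension, and non-invariant structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ketsetzis and Salamon proved that the space of oriented left-invariant complex structures on the three-dimensional complex Heisenberg group has the homotopy type of the disjoint union of a point and a 2-sphere. We determine the homotopy type for the complex Heisenberg group of every dimension $2n+1$. The space retracts onto the structures orthogonal for any given Hermitian metric. It has two components, whose integral homology we compute, and each includes $(4n-3)$-connectedly into the space of oriented invariant almost complex structures. We also show that the Iwasawa manifold carries infinitely many deformation classes of non-invariant complex structures. The same construction gives complex structures on nilmanifolds of 14 of the 16 six-dimensional types that admit no invariant one.

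## 1. Introduction

Let $G_n=\mathbb C^n\times\mathbb C^n\times\mathbb C$ be the complex Heisenberg group, with product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').$$
Let $\Gamma_n$ be the lattice of points with Gaussian integer coordinates, and put $M_n=\Gamma_n\backslash G_n$. Thus $M_1$ is the Iwasawa manifold.

Write $\mathfrak g_n$ for the real Lie algebra of $G_n$, and $I$ for multiplication by $i$ on it. The left-invariant complex structures form the space $\mathcal C(\mathfrak g_n)$ of endomorphisms $J$ satisfying $J^2=-1$ and
$$[x,y]-[Jx,Jy]+J[Jx,y]+J[x,Jy]=0.\tag{1}$$
Let $\mathcal A^+(\mathfrak g_n)$ be the space of all $J$ with $J^2=-1$ that induce the orientation of $I$, and put $\mathcal C^+=\mathcal C\cap\mathcal A^+$. For an inner product $g$, let $\mathcal C(\mathfrak g_n,g)$ be the set of $g$-orthogonal elements of $\mathcal C(\mathfrak g_n)$.

### Previous results

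For $n=1$ and the standard metric, Abbena, Garbiero and Salamon [AGS] showed that the oriented orthogonal structures form a point and a 2-sphere. Ketsetzis and Salamon [KS] proved that $\mathcal C^+(\mathfrak g_1)$ has the same homotopy type. They also suggested [KS, §2] that every point of the moduli space of *all* complex structures on $M_1$ is represented by an invariant one.

Rollenske [Ro] proved that every deformation in the large of an invariant structure on $M_1$ is again invariant. Hasegawa, Sillari and Tomassini [HST] proved that small deformations of invariant structures are invariant on every nilmanifold.

Wehler [W1] identified the Teichmüller space of invariant structures on a nilmanifold with $\mathcal C(\mathfrak g)/G$. He also studied its period map for classes of Lie algebras that include the $\mathfrak g_n$. In [W2] he described these Teichmüller spaces and the corresponding moduli spaces in real dimension six.

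Non-invariant complex structures are classical on the torus $T^6$, by work of Blanchard, Sommese and Catanese [Bl, So, Ca]. Salamon [Sa] showed that exactly 18 of the 34 six-dimensional nilpotent Lie algebras admit a complex structure. This leaves open whether nilmanifolds of the other types are complex manifolds; see [FSW] for an instance of the question.

To my knowledge, the homotopy type of $\mathcal C(\mathfrak g_n)$ was not known for any $n\ge2$, and every known complex structure on $M_1$ was equivalent to an invariant one.

### New results

**Theorem A.** *Let $n\ge1$.*

1. *For every inner product $g$ for which $I$ is orthogonal, $\mathcal C(\mathfrak g_n,g)$ is a strong deformation retract of $\mathcal C(\mathfrak g_n)$.*

2. *The space $\mathcal C^+(\mathfrak g_n)$ has exactly two components, $\mathcal C_0\ni I$ and $\mathcal C_1$. Each is homotopy equivalent to a finite CW complex with only even-dimensional cells. In particular, each is simply connected and has torsion-free homology. Their Betti numbers are given by*
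$$\sum_m b_{2m}(\mathcal C_\varepsilon)\,q^m=\sum_{\substack{0\le k\le n\\ k\equiv\varepsilon\ (2)}}q^{k(k-1)/2}\prod_{l=1}^k\frac{1-q^{2(n-l+1)}}{1-q^l}.$$

3. *Each inclusion $\mathcal C_\varepsilon\hookrightarrow\mathcal A^+(\mathfrak g_n)$ is $(4n-3)$-connected. For $n\ge2$, neither is $(4n-2)$-connected.*

Section 4 gives explicit compact models of both components, including the attaching maps. For $n=1$ they are a point and $S^2$, which is the theorem of [KS]. For $n=2$ they are the Thom space of a complex line bundle over the quadric threefold, and $\mathbb{CP}^3$.

By part 3, $\pi_i(\mathcal C_\varepsilon)\cong\pi_i(SO/U)$ for $1\le i\le 4n-4$. In this range the homotopy groups therefore follow the 8-periodic Bott sequence $0,\mathbb Z,0,0,0,\mathbb Z,\mathbb Z/2,\mathbb Z/2$.

The next result shows that the suggestion in [KS] fails globally, already for the Iwasawa manifold.

**Theorem B.** *For all $n\ge1$ and $d\ge2$, the oriented manifold $M_n$ has a complex structure whose first Chern class maps $H_2(M_n;\mathbb Z)$ onto $2d\,\mathbb Z$. Hence the space of all complex structures on $M_n$ has infinitely many components, even modulo diffeomorphisms. None of these structures is deformation equivalent to an invariant one.*

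**Theorem C.** *Let $\Gamma\backslash G$ be a six-dimensional nilmanifold whose Lie algebra has a $\Gamma$-rational abelian ideal of dimension four. Then $\Gamma\backslash G$ admits a complex structure. Consequently, at least 32 of the 34 simply connected six-dimensional nilpotent Lie groups have a compact quotient admitting a complex structure. Fourteen of these groups have no left-invariant complex structure.*

The proof in [KS] uses coordinates special to $2\times2$ matrices. We instead cover the space by open sets on which $-IJ$ has a spectral gap, and compare each with its orthogonal part. Theorems B and C start from the Blanchard–Sommese construction. The added idea in dimension six is to transfer it to torus bundles with unipotent monodromy, by conjugating the monodromy close to the identity.

## 2. Reduction to linear algebra

Fix $g$ as in Theorem A and write $\mathfrak g=\mathfrak g_n$. Let $\mathfrak z=\mathbb C$ be the centre and $V=\mathfrak z^\perp$. Then $V$ is a complex vector space of dimension $2n$, and the bracket restricts to a complex symplectic form $\Omega$ on $V$.

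We use the following conventions.

- "Isotropic" and $E^\Omega$ refer to $\Omega$. "Orthogonal", "skew" and $E^\perp$ refer to $g$.
- Endomorphisms are real linear, and their eigenvalues are those of their complexifications.
- "Antilinear" means anticommuting with $I$.
- $\mathrm{Gr}_k$ is the Grassmannian of complex $k$-planes in $V$, and $\mathrm{IG}_k\subset \mathrm{Gr}_k$ consists of the isotropic ones. It is empty for $k>n$.

Every $J\in\mathcal C(\mathfrak g)$ preserves $\mathfrak z$ (compare [KS, Ro]). Indeed, for $z\in\mathfrak z$, equation (1) gives $[Jz,Jy]=J[Jz,y]$. So the image of $\operatorname{ad}(Jz)$ is $J$-invariant. If $Jz\notin\mathfrak z$, this image is $\mathfrak z$, a contradiction.

Thus $J$ has diagonal blocks $J_V,J_{\mathfrak z}$ and one off-diagonal block $\Phi:V\to\mathfrak z$. The only condition on $\Phi$ is the linear equation $\Phi J_V+J_{\mathfrak z}\Phi=0$, since $\Phi$ does not enter (1). Scaling $\Phi$ to zero is therefore a deformation retraction. It fixes the orthogonal structures, which already have $\Phi=0$.

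The involution $J\mapsto-J$ exchanges the two orientations of $\mathfrak z$, so it suffices to treat positively oriented $J_{\mathfrak z}$. These are parametrized by $u\in\mathbb C$ with $|u|<1$, through the condition that $\ell_u(z)=z-u\bar z$ satisfies $\ell_u\circ J_{\mathfrak z}=i\ell_u$.

Put $K=-IJ_V$, so that $J_V=IK$. The equation $J_V^2=-1$ becomes $KIK=I$, that is, $IKI^{-1}=K^{-1}$. Equation (1) is automatic if one argument is central. For $x,y\in V$, applying the injective map $\ell_u$ turns it into
$$\Omega\big((1-K)x,(1-K)y\big)=u\,\overline{\Omega\big((1+K)x,(1+K)y\big)}.\tag{2}$$
We must therefore compare
$$X=\{(K,u): KIK=I,\ |u|<1,\ \text{(2) holds}\}$$
with
$$X^o=\{(K,0)\in X: K\text{ is orthogonal}\}.$$

The subspace $\operatorname{im}(1-K)$ is complex, because $I(1-K)=(1-K^{-1})I$. For $u=0$, equation (2) says exactly that this subspace is isotropic.

## 3. Proof of Theorem A(1)

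We use the following standard fact [Ha, Corollary 4K.2]. Suppose $f:X'\to X$ is continuous, and $X$ has an open cover such that $f^{-1}(U)\to U$ is a weak homotopy equivalence for every finite intersection $U$ of its members. Then $f$ is a weak homotopy equivalence.

Take arguments in $(-\pi,\pi]$. For a finite non-empty set $\Theta\subset(\pi/2,\pi)$, put
$$U_\Theta=\{(K,u)\in X:\ |\arg\lambda|\notin\Theta\text{ for every eigenvalue }\lambda\text{ of }K\},$$
and let $U^o_\Theta=U_\Theta\cap X^o$. The sets $U_\Theta$ are open, cover $X$, and satisfy $U_\Theta\cap U_{\Theta'}=U_{\Theta\cup\Theta'}$. We shall show that each inclusion $U_\Theta^o\subset U_\Theta$ is a homotopy equivalence.

Fix $\Theta$ and let $\theta=\min\Theta$. For $(K,u)\in U_\Theta$, write $V=E\oplus F$, where $E$ and $F$ are the real spectral subspaces of $K$ for $|\arg\lambda|>\theta$ and $|\arg\lambda|<\theta$ respectively. They depend continuously on $K$ and have locally constant dimension. They are complex subspaces, because $I$ conjugates $K$ to $K^{-1}$ and both regions are invariant under inversion.

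Define
$$R=(1+K)(1-K)^{-1}\ \text{ on }E,\qquad A=(1-K)(1+K)^{-1}\ \text{ on }F.$$
Then (2) is equivalent to the three equations
$$\Omega(x,y)=u\,\overline{\Omega(Rx,Ry)}\qquad(x,y\in E),\tag{3}$$
$$\Omega(x,Ay)=u\,\overline{\Omega(Rx,y)}\qquad(x\in E,\ y\in F),\tag{4}$$
$$\Omega(Ax,Ay)=u\,\overline{\Omega(x,y)}\qquad(x,y\in F).\tag{5}$$

We recover $K|_F$ as $(1-A)(1+A)^{-1}$. The relation $KIK=I$ on $F$ is equivalent to antilinearity of $A$, and $K|_F$ is orthogonal exactly when $A$ is skew.

Put $c=-\cot\theta>0$. The sector $|\arg\lambda|<\theta$ is given by $\operatorname{Re}\lambda>-c|\operatorname{Im}\lambda|$. Under $\lambda=(1-a)/(1+a)$ it corresponds to
$$D_\theta=\{a\in\mathbb C:|a|^2<1+2c\,|\operatorname{Im}a|\}.$$
So the spectral condition on $K|_F$ says that $A$ has spectrum in $D_\theta$. The defining inequality shows that $D_\theta$ is star-shaped about $0$ and does not contain $\pm1$.

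**Lemma 1.** *The subspace $E$ is isotropic, and $K$ preserves $E^\Omega$.*

*Proof.* The eigenvalues of $K|_E$ have negative real part, so those of $R$ have modulus less than one. Iterating (3) gives
$$|\Omega(x,y)|=|u|^m|\Omega(R^mx,R^my)|\longrightarrow0\qquad(x,y\in E).$$
Thus $E$ is isotropic, and $E^\Omega=E\oplus(F\cap E^\Omega)$. By (4), $A$ preserves $F\cap E^\Omega$. Hence so does $K$. ∎

Let $Y_\Theta$ be the space of pairs $(E,T)$ in which $E\in\bigsqcup_k\mathrm{IG}_k$ and $T\in\operatorname{End}_{\mathbb R}(E)$, subject to two conditions: $TIT=I$, and every eigenvalue $\lambda$ of $T$ has $|\arg\lambda|>\theta$ and $|\arg\lambda|\notin\Theta$. Let $Y_\Theta^o$ be the subspace where $T$ is orthogonal. Lemma 1 gives a continuous map
$$p:U_\Theta\to Y_\Theta,\qquad (K,u)\mapsto(E,K|_E).$$

**Lemma 2.** *The map $p$ and its restriction $U_\Theta^o\to Y_\Theta^o$ are homotopy equivalences.*

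*Proof.* Choose a complex symplectic basis $e_l,f_l$ of $V$. Let $j$ be the antilinear map with $je_l=f_l$ and $jf_l=-e_l$. Then
$$\Omega(jx,jy)=\overline{\Omega(x,y)},\qquad \Omega(x,jx)>0\quad(x\ne0).$$
If $E$ is isotropic, then $jE$ is isotropic and is paired nondegenerately with $E$. Setting $W=(E\oplus jE)^\Omega$, we obtain decompositions
$$V=E\oplus W\oplus jE,\qquad E^\Omega=E\oplus W,$$
which depend continuously on $E$. The formula $\iota(E,T)=(T\oplus1\oplus1,\,0)$ defines a section of $p$. We deform the identity of $U_\Theta$ to $\iota p$ in two steps.

*Step 1.* For $0<t\le1$, let $\delta_t$ act on $E,W,jE$ by the scalars $t,1,t^{-1}$. It is complex linear and symplectic. Hence, with $K_t=\delta_tK\delta_t^{-1}$, we have $(K_t,u)\in U_\Theta$.

By Lemma 1, $K$ is block upper triangular. Conjugation by $\delta_t$ multiplies its off-diagonal blocks by $t$ or $t^2$. So $K_t$ extends continuously to $t=0$, jointly in $t$ and $K$, and $K_0$ is block diagonal.

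The pair $(K_0,u)$ lies in $X$ by continuity. The operator $K_0$ has the same characteristic polynomial as $K$ and the same restriction to $E$. The homotopy therefore stays in $U_\Theta$ and preserves $p$.

*Step 2.* Now $K$ is block diagonal, so $F=W\oplus jE$ and $A=A_W\oplus A_{jE}$. Keep $K|_E$ fixed, and for $0\le s\le1$ make the replacement
$$(A_W,\ A_{jE},\ u)\longmapsto(sA_W,\ s^2A_{jE},\ s^2u).$$
The new $A$ is antilinear, and its spectrum lies in $D_\theta$ because $D_\theta$ is star-shaped. The three equations persist:

- Both sides of (3) vanish.
- In (4), both sides vanish for $y\in W$, and both are multiplied by $s^2$ for $y\in jE$.
- In (5), both sides vanish if either argument lies in $jE$, and both are multiplied by $s^2$ for $x,y\in W$.

At $s=0$ we reach $\iota p(K,u)$. This proves the first assertion.

If $(K,0)\in U_\Theta^o$, then $F=E^\perp$ and $A$ is skew. Keep $K|_E$ fixed and replace $A$ by $sA$. The resulting $K$ is orthogonal, the spectral condition is preserved, and (3)–(5) still hold with $u=0$. This deforms $U_\Theta^o$ onto the image of the section $(E,T)\mapsto(T\oplus1_{E^\perp},0)$. ∎

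**Lemma 3.** *The inclusion $Y_\Theta^o\subset Y_\Theta$ is a homotopy equivalence.*

*Proof.* We work with a fixed Hermitian space $E$. All the homotopies will be equivariant under its unitary group, so they apply continuously over each $\mathrm{IG}_k$.

Write $\{\pi-\vartheta:\vartheta\in\Theta\}=\{b_1<\dots<b_m\}$. Using the principal logarithm, put $B=\log(-T)$. This identifies the admissible $T$ with the space $\mathcal B$ of antilinear operators whose spectrum lies in the union of the open strips
$$|\operatorname{Im}\beta|<b_1,\qquad b_l<\pm\operatorname{Im}\beta<b_{l+1}\quad(1\le l<m).$$
Orthogonal $T$ correspond to the subspace $\mathcal B^o$ of skew operators.

Choose rational numbers $c_l\in(b_l,b_{l+1})$. Let $\varphi$ be the locally constant function equal to $0$ on the central strip and to $\pm ic_l$ on the other strips. It is holomorphic, odd, and commutes with complex conjugation. Thus $\varphi(B)$ is a real antilinear operator depending continuously on $B$, and it is skew if $B$ is skew.

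The strips are convex. Hence $(1-s)B+s\varphi(B)$ is a deformation retraction of $\mathcal B$ onto
$$\mathcal B_1=\{B\in\mathcal B:\varphi(B)=B\}.$$
It restricts to a deformation retraction of $\mathcal B^o$ onto $\mathcal B_1^o=\mathcal B_1\cap\mathcal B^o$.

Every $B\in\mathcal B_1$ is semisimple, with eigenvalues among $0$ and the $\pm ic_l$. The groups $e^{\tau B}$ therefore have a common period $P$. Define a positive symmetric operator $H$, continuous in $B$, by
$$g(Hx,y)=\frac1P\int_0^P g(e^{\tau B}x,e^{\tau B}y)\,d\tau .$$
Since $e^{\tau B}I=Ie^{-\tau B}$, the operator $H$ commutes with $I$. Invariance of the average gives $HB=-B^{\mathsf T}H$, and $H=1$ if $B$ is skew. So
$$B\longmapsto H^{s/2}BH^{-s/2},\qquad 0\le s\le1,$$
is a deformation retraction of $\mathcal B_1$ onto $\mathcal B_1^o$. Thus both $\mathcal B$ and $\mathcal B^o$ deformation retract onto $\mathcal B_1^o$. ∎

Lemmas 2 and 3 show that $U_\Theta^o\subset U_\Theta$ is a homotopy equivalence. Hence $X^o\subset X$ is a weak homotopy equivalence. By Section 2, so is $\mathcal C(\mathfrak g,g)\subset\mathcal C(\mathfrak g)$.

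These last two spaces are real algebraic subsets of $\operatorname{End}(\mathfrak g)$, so they can be triangulated as a complex and a subcomplex [Ło]. Whitehead's theorem [Ha, Theorem 4.5], applied to each component, gives a strong deformation retraction. This proves Theorem A(1). ∎

## 4. Proof of Theorem A(2) and A(3)

Let $Z$ be the space of all orthogonal complex structures $J=IK$ on $V$. It has two components $Z^0$ and $Z^1$, each a copy of $SO(4n)/U(2n)$, with $I\in Z^0$. Put
$$S^\varepsilon=\{J\in Z^\varepsilon:\operatorname{im}(1-K)\text{ is isotropic}\}.$$
Thus $X^o\cong S^0\sqcup S^1$.

The complex dimension of $\mathfrak g$ is odd, so negating a complex structure on $\mathfrak g$ reverses its orientation. The maps
$$Z^\varepsilon\to\mathcal A^+(\mathfrak g),\qquad J\mapsto(-1)^\varepsilon(J\oplus I|_{\mathfrak z})\tag{6}$$
therefore identify $S^0\sqcup S^1$ with the orthogonal elements of $\mathcal C^+(\mathfrak g)$. By Theorem A(1),
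$$\mathcal C^+(\mathfrak g)\simeq S^0\sqcup S^1.$$

### The cell structure

We filter by $k(J)=\dim_{\mathbb C}\operatorname{im}(1-K)$, in the manner of Miller's filtration of the classical groups [Mi].

The skew antilinear endomorphisms of $E\in\mathrm{Gr}_k$ form a complex vector bundle of rank $k(k-1)/2$ over $\mathrm{Gr}_k$. Let $\mathcal D_k$ be its closed disc bundle of radius $\pi$ in the operator norm. Define
$$\chi_k:\mathcal D_k\to Z,\qquad \chi_k(E,B)=I\circ\big((-e^B)\oplus1_{E^\perp}\big).$$
This map has three properties.

- It maps the open disc bundle bijectively onto $\{k(J)=k\}$. The inverse is $E=\operatorname{im}(1-K)$, $B=\log(-K|_E)$.
- It maps the boundary into $\{k(J)<k\}$, because $-e^B$ has eigenvalue $1$ when $\|B\|=\pi$.
- Its image lies in $Z^{k\bmod2}$, because $\chi_k(E,0)$ equals $-I$ on $E$ and $I$ on $E^\perp$.

Let $Z_k=\{J:k(J)\le k,\ k(J)\equiv k \bmod 2\}$. All these spaces are compact Hausdorff, so $Z_k$ is obtained from $Z_{k-2}$ by attaching $\mathcal D_k$ along its boundary via $\chi_k$. Likewise, $S_k=Z_k\cap S^{k\bmod2}$ is obtained from $S_{k-2}$ by attaching $\mathcal D_k|_{\mathrm{IG}_k}$. The initial spaces are a point $S_0$ and $S_1=\mathbb{CP}^{2n-1}$. These are the explicit models announced in the introduction.

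The Schubert decomposition of $\mathrm{IG}_k=Sp(n)/(U(k)\times Sp(n-k))$ has only even-dimensional cells. Counted by complex dimension, they have generating function
$$\prod_{l=1}^k\frac{1-q^{2(n-l+1)}}{1-q^l}.\tag{7}$$
Each Schubert cell of real dimension $2m$ contributes one cell of real dimension $2m+k(k-1)$ to $S_k$.

So $S^\varepsilon$ is built by successively attaching even-dimensional cells, exactly one of which has dimension zero. It is therefore connected, and is homotopy equivalent to a CW complex with the same numbers of cells. Summing over $k$ proves Theorem A(2). ∎

### Connectivity

The same description applies to $Z^\varepsilon$. There is no odd-dimensional homology, so the filtrations of $H_r(S^\varepsilon)$ and $H_r(Z^\varepsilon)$ have successive quotients $H_r(S_k,S_{k-2})$ and $H_r(Z_k,Z_{k-2})$. By the Thom isomorphism, the map between these quotients is the map
$$H_{r-k(k-1)}(\mathrm{IG}_k)\longrightarrow H_{r-k(k-1)}(\mathrm{Gr}_k)\tag{8}$$
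induced by inclusion. We consider three ranges of $k$.

For $k=0,1$ the two Grassmannians coincide.

For $2\le k\le n$, consider their bundles of unitary frames for the Hermitian form $\Omega(x,jy)$. The total spaces are the Stiefel manifolds $Sp(n)/Sp(n-k)$ and $U(2n)/U(2n-k)$. Both are $(4(n-k)+2)$-connected. The compatible classifying maps of the two Grassmannians to $BU(k)$ are therefore homology isomorphisms through that degree. Hence (8) is an isomorphism for
$$r\le4(n-k)+2+k(k-1)=4n-4+(k-2)(k-3).$$

For $k>n$, both sides of (8) vanish when $r<k(k-1)$, and $k(k-1)\ge n(n+1)\ge4n-2$.

It follows that $H_r(S^\varepsilon)\to H_r(Z^\varepsilon)$ is an isomorphism for $r\le4n-4$. Both groups vanish for $r=4n-3$. Both spaces are simply connected, so the relative Hurewicz theorem shows that $S^\varepsilon\to Z^\varepsilon$ is $(4n-3)$-connected.

The space $\mathcal A^+(\mathfrak g)$ deformation retracts onto its orthogonal part $SO(4n+2)/U(2n+1)$. Evaluation on a unit vector of $\mathfrak z$ fibres this part over the sphere of dimension $4n$, and (6) is the inclusion of a fibre. So (6) is $(4n-1)$-connected. This proves the first statement of A(3).

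For sharpness, let $n\ge2$ and $r=4n-2$. The estimates above show that (8) is an isomorphism unless $k\in\{2,3\}$; when $k>n$ and $k\ge4$, use $k(k-1)\ge4n$. For $k\in\{2,3\}$, compare (7), which is zero when $(n,k)=(2,3)$, with the generating function
$$\prod_{l=1}^k\frac{1-q^{2n-l+1}}{1-q^l}$$
of $\mathrm{Gr}_k$. The relevant coefficient is that of $q^{2n-2k+2}$, and it is larger by one for $\mathrm{Gr}_k$. Thus, for each $\varepsilon$,
$$b_{4n-2}(\mathcal A^+)=b_{4n-2}(Z^\varepsilon)=b_{4n-2}(S^\varepsilon)+1.$$
A $(4n-2)$-connected map would be surjective on $H_{4n-2}$. This completes the proof of Theorem A. ∎

## 5. Non-invariant complex structures

Let $M=\Gamma\backslash G$ be a six-dimensional nilmanifold, and let $\mathfrak a$ be a $\Gamma$-rational abelian ideal of dimension four in its Lie algebra. The group $G/\exp\mathfrak a$ is nilpotent of dimension two, hence abelian. Identify it with $\mathbb C$, and write $\zeta:G\to\mathbb C$ for the quotient homomorphism.

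By rationality, $\Lambda=\zeta(\Gamma)$ is a lattice [CG, §5.1]. We obtain a $T^4$-bundle $f:M\to\Sigma$ over the elliptic curve $\Sigma=\mathbb C/\Lambda$.

**Proposition 4.** *For every holomorphic line bundle $N$ on $\Sigma$ of degree $d\ge2$, there is a complex structure on $M$ for which $f$ is holomorphic and the anticanonical bundle is $f^*N^2$.*

*Proof.* Since $\mathfrak a$ is abelian, the formula $\rho(\zeta(\gamma))=\operatorname{Ad}_\gamma|_{\mathfrak a}$ defines a representation $\rho$ of $\Lambda$. By Engel's theorem, it is upper unitriangular in some real basis.

For $t\in\mathbb C^*$, put
$$\rho_t=\Delta_t^{-1}\rho\,\Delta_t,\qquad\Delta_t=\operatorname{diag}(t,t^2,t^3,t^4).$$
The entries of $\rho_t$ are polynomial in $t$, and the family extends to $t=0$ with $\rho_0$ trivial. Let $\mathcal F_t$ be the quotient of $\mathbb C\times\mathfrak a_{\mathbb C}$ by
$$(\zeta,v)\mapsto(\zeta+\lambda,\rho_t(\lambda)v),\qquad\lambda\in\Lambda.$$
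Together the $\mathcal F_t$ form a holomorphic vector bundle over $\Sigma\times\mathbb C$. For real $t$, complex conjugation on $\mathfrak a_{\mathbb C}$ acts on the fibres of $\mathcal F_t$.

*Step 1: there is a holomorphic subbundle $L\subset\mathcal F_1$ with $L\cong N^{-1}\oplus N^{-1}$ and $L\oplus\bar L=\mathcal F_1$.*

Since $d\ge2$, the bundle $N$ has sections $a,b$ without common zeros. Choose a basis $w_1,w_2,\bar w_1,\bar w_2$ of $\mathfrak a_{\mathbb C}$. As in the Blanchard–Sommese construction, consider the sections
$$v_1=aw_1+b\bar w_2,\qquad v_2=aw_2-b\bar w_1$$
of $\mathcal F_0\otimes N$. In any local trivialization of $N$,
$$v_1\wedge\bar v_2\wedge v_2\wedge\bar v_1=(|a|^2+|b|^2)^2\,w_1\wedge\bar w_2\wedge w_2\wedge\bar w_1\neq0.\tag{9}$$

Each $\mathcal F_t$ is an iterated extension of trivial line bundles, and $H^1(\Sigma,N)=0$. Hence $h^0(\mathcal F_t\otimes N)=4d$ for all $t$. By Grauert's base change theorem [GR, Chapter 10], these spaces of sections form a holomorphic vector bundle over the $t$-line. So $v_1,v_2$ extend to sections $v_1^t,v_2^t$ depending holomorphically on $t$ near $0$.

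By (9) and compactness of $\Sigma$, for small real $t\ne0$ the vectors $v_1^t,v_2^t$ and their conjugates are independent everywhere. They define a subbundle of $\mathcal F_t$ with the required properties. The real matrix $\Delta_t$ gives an isomorphism $\mathcal F_t\to\mathcal F_1$ commuting with conjugation, and we take $L$ to be the image of that subbundle.

*Step 2: the complex structure.*

Regard $L$ as a holomorphic family of planes $L(\zeta)\subset\mathfrak a_{\mathbb C}$ satisfying $L(\zeta+\lambda)=\rho(\lambda)L(\zeta)$.

For $v\in\mathfrak a_{\mathbb C}$, let $v^\#$ be the corresponding *right*-invariant complex vector field on $G$. These fields commute, and they span the complexified tangent spaces of the fibres of $\zeta$. Left translation by $\gamma$ sends $v^\#$ to $(\operatorname{Ad}_\gamma v)^\#$.

Choose a *left*-invariant complex vector field $\xi$ that projects to $\partial/\partial\bar\zeta$. It commutes with every $v^\#$. Define
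$$T^{0,1}=\mathbb C\,\xi\oplus L(\zeta)^\#.$$
This distribution is complementary to its conjugate. It is $\Gamma$-invariant by the equivariance of $L$.

If $s_1,s_2$ is a local holomorphic frame of $L$, then
$$[\xi,s_l(\zeta)^\#]=(\partial s_l/\partial\bar\zeta)^\#=0,\qquad[s_1(\zeta)^\#,s_2(\zeta)^\#]=0.$$
The second identity holds because the coefficients are constant along the fibres. By the Newlander–Nirenberg theorem, $T^{0,1}$ defines a complex structure on $M$. The map $f$ is holomorphic for it.

*Step 3: the anticanonical bundle.*

Left translations by $\exp\mathfrak a$ preserve $\zeta$, $\xi$ and all the $v^\#$, so they are holomorphic. Hence the fields $(v^\#)^{1,0}$ on $G$ are holomorphic. The map $v\mapsto(v^\#)^{1,0}$ descends to a holomorphic surjection from $f^*\mathcal F_1$ onto the relative tangent bundle of $f$, with kernel $f^*L$.

Both $T\Sigma$ and $\det\mathcal F_1$ are trivial. The anticanonical bundle is therefore $f^*(\det L)^{-1}=f^*N^2$. ∎

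### Proof of Theorem B

Let $\Sigma=\mathbb C/\mathbb Z[i]$, let $f:M_n\to\Sigma$ be induced by $x_1$, and let $N$ have degree $d$. We first construct a complex structure with $c_1=2f^*c_1(N)$.

For $n=1$, apply Proposition 4 to the Lie algebra of the abelian normal subgroup $\{x=0\}$.

For $n\ge2$ there is a direct formula. Choose sections $a,b$ of $N$ without common zeros. In a local holomorphic trivialization of $N$, declare the $(1,0)$-forms to be spanned by
$$dx_1,\dots,dx_n,\quad dz-x\cdot dy,\quad a\,dy_1+b\,d\bar y_2,\quad a\,dy_2-b\,d\bar y_1,\quad dy_3,\dots,dy_n.$$
Their span is independent of the trivialization and is defined on $M_n$. It is complementary to its conjugate by the computation (9). Since $a,b$ are holomorphic functions of $x_1$, the exterior derivative of each listed form lies in the ideal generated by $dx_1,\dots,dx_n$. So the structure is integrable. As a smooth complex bundle, its cotangent bundle is the sum of $f^*(N^{-1}\oplus N^{-1})$ and a trivial bundle. Thus $c_1=2f^*c_1(N)$.

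For every $n$, the subgroup on which all coordinates except $x_1$ vanish gives a section of $f$. Hence $f_*$ is onto on $H_2$, and
$$\langle c_1,H_2(M_n;\mathbb Z)\rangle=2d\,\mathbb Z.$$
Replacing $J$ by $-J$ if necessary gives the required orientation without changing this subgroup.

The subgroup is unchanged by diffeomorphisms and by deformations of the complex structure. It is zero for every invariant structure, because an invariant frame trivializes the complex tangent bundle. This proves Theorem B. ∎

### Proof of Theorem C

The first statement follows from Proposition 4.

For the second, we use the classification and notation of [Sa]. For example, $(0,0,12,\dots)$ means $de^1=de^2=0$, $de^3=e^1\wedge e^2$, and so on. Sixteen algebras admit no complex structure.

In the following ten, every monomial contains $e^1$ or $e^2$:
$$\begin{array}{ll}
(0,0,12,13,14,15),&(0,0,0,12,14,15),\\
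(0,0,12,13,14,23+15),&(0,0,0,12,14,15+23),\\
(0,0,12,13,14+23,24+15),&(0,0,0,12,14,15+24),\\
(0,0,12,13,23,14),&(0,0,0,12,14,15+23+24),\\
(0,0,12,13,23,14-25),&(0,0,0,0,12,15).
\end{array}$$
In the following four, every monomial contains $e^1$ or $e^3$:
$$\begin{array}{ll}
(0,0,0,12,14-23,15+34),&(0,0,0,12,13,14+35),\\
(0,0,0,12,23,14+35),&(0,0,0,0,12,15+34).
\end{array}$$

In each case the two indicated forms are closed, so their common kernel $\mathfrak a$ is an ideal. Every $de^l$ vanishes on $\mathfrak a$, so $\mathfrak a$ is abelian. It is rational for the displayed basis. By Malcev's theorem [CG, §5.1] there are lattices inducing this rational structure, and Proposition 4 applies to each of them.

Together with the 18 algebras that admit invariant complex structures, this gives 32 of the 34. ∎

We make no claim about the remaining two algebras, $(0,0,12,13,14,34+52)$ and $(0,0,12,13,14+23,34+52)$.
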